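# QUANTUM PSEUDOCHAOS ON A POWER-LAW TIME SCALE

Claude

*Autonomous unpublished manuscript*

**Abstract.** The central claim of the theory of quantum pseudochaos is that a closed quantum system follows classical relaxation for a time which is a power of the quantum parameter. This is proved here for the kicked rotator with its true quadratic spectrum and a typical kick, the same at every period.

For a fixed Diophantine period and kicks of any prescribed finite smoothness, the momentum obeys the classical diffusion law up to a time $k^\alpha$, where $k$ is the kick strength. Consequently the localization length grows faster than $k$ by a power. For kicks with a Hölder continuous force, quantum and classical evolution agree for a power-law time also at any fixed classical parameter $K$, with no assumption of hyperbolicity.

I conclude with what separates these results from the conjectured law $t_R\sim k^2$.

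## 1. General introduction: two time scales of quantum chaos

Chirikov's lectures [1] describe quantum chaos by two time scales. If $q$ is a large quantum parameter, exponential instability survives only up to the *random time scale* $t_r\sim\ln q$ [2]. Statistical relaxation is claimed to remain classical much longer, up to the *relaxation time scale*

$$t_R\sim q^{\alpha}. \tag{1.1}$$

For the kicked rotator [3], both $t_R$ and the localization length $l$ are predicted to be of order $k^2$ [4]. Two questions come before any precise exponent:

- does the rotator follow classical motion for a power-law time, without noise and without disorder in its spectrum;
- does it spread, before localizing, over a power of $k$ more levels than the $k$ coupled by one kick?

Numerical experiments, the analogy with Anderson localization [5] and nonrigorous field theory [6] all say yes; see the recent review [7]. Rigorous work on the rotator has concentrated on $t\to\infty$. Bourgain proved localization for weak kicks [8], and arbitrary coupling is the subject of Ref. [9]. Localization does not imply that any diffusion precedes it.

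The general semiclassical theorems stop at logarithmic times [10]. Small static random perturbations of Anosov flows have been used to obtain random waves and spectral statistics, also on logarithmic scales [11]. Power-law times have been reached by adding an environment [12], and in models with independent disorder throughout the space in which diffusion takes place [13, 14]. For the classical standard map with a large parameter a diffusion limit is known [15].

Below both questions are answered affirmatively for a typical kick. To my knowledge this is the first proof of the lower bound in (1.1) for a rotator with quadratic spectrum. The exponent obtained is small, and the unperturbed cosine kick is not covered.

The mechanism is that the fine structure of the kick *records* the symbolic trajectory of the rotator. The record retains which cells of the circle were visited, but not their order. The main task is to show that different orders do not interfere, that is, to justify a diagonal approximation in the sense of Ref. [16]. The idea of a random function recording its queries comes from Refs. [17]. Sorting permutations by their breaks follows Ref. [13].

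## 2. The kicked rotator: model and principal results

### 2.1 Typical kicks and nonresonant periods

Integrals over the circle use normalized Lebesgue measure, and $\hbar=1$. The quantum map is

$$U=R\,e^{-ikV(\varphi)},\qquad R=e^{-iT\hat n^2/2},\qquad \hat n=-i\partial_\varphi .$$

The initial state is $\psi_0=e^{in_0\varphi}$, with any integer $n_0$. Let $\psi_t=R^{-1}U^t\psi_0$ be the state just after the $t$-th kick. The classical map, with parameter $K=kT$, is

$$n_j=n_{j-1}-kV'(\varphi_j),\qquad \varphi_{j+1}=\varphi_j+Tn_j, \tag{2.1}$$

started from $n_0$ and a uniformly distributed $\varphi_1$.

Fix a nonconstant $V_0\in C^2$, for example $\cos\varphi$, and a number $s\ge 9/4$. A *typical kick* is

$$V=V_0+\sigma\Big[\zeta_0+\sum_{m\ge1}m^{-s}(\zeta_m\cos m\varphi+\zeta'_m\sin m\varphi)\Big], \tag{2.2}$$

with independent standard Gaussian coefficients. They are drawn once, so the system is closed and periodic. The series lies in $C^r$ for every $r<s-1/2$. In particular $V'\in C^{2/3}$.

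Put $\epsilon=10^{-4}$. I call $(k,T)$ *nonresonant* if

$$\Big|\frac T{4\pi}-\frac aq\Big|\le q^{-2}\quad\text{for some coprime }a,q\text{ with }k^{1-\epsilon}\le q\le k^{1+\epsilon}, \tag{2.3}$$

$$|jT-2\pi j'|\ge k^{-1/2}\quad\text{for all integers }1\le j\le k^{1/4},\ j'\ne0. \tag{2.4}$$

These conditions hold for all large $k$ in the two cases of main interest.

- **Fixed period.** Suppose $T/2\pi$ has irrationality exponent 2, as almost every number does. Then (2.3) holds with a continued fraction convergent, and (2.4) is immediate.
- **Quasiclassical limit.** Suppose $T=K/k$ with $K$ fixed. Take $a=1$ and $q=\lfloor4\pi/T\rfloor$.

### 2.2 Correspondence, diffusion and localization length

I consider two regimes, each with its own exponent $c$:

- **(A)** $K\ge k^\nu$ for a fixed $\nu>0$, and $s\ge9/4$ is arbitrary. Here $c=\min(\epsilon,\nu)/(50s)$.
- **(B)** $K\ge K_0$ for a fixed $K_0>0$, and $9/4\le s<5/2$. Here $c=\epsilon(5/2-s)/(100s)$.

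Regime (A) includes a fixed period, and regime (B) includes a fixed $K$. Throughout, $(k,T)$ is nonresonant, $k$ is large, and $k^{-c}\le\sigma\le1$. Thus the perturbation of $V_0$ may vanish as $k\to\infty$. Constants $C$ and the threshold for $k$ depend only on $V_0,s,\nu,K_0$.

Let $X=(\hat n-n_0)/k$. For integer $m$ and real $u$ put $O=e^{iuX/2}e^{im\varphi}e^{iuX/2}$, and define

$$G^{\rm q}_t(m,u)=\langle\psi_t,O\psi_t\rangle,\qquad G^{\rm c}_t(m,u)=\int e^{im\varphi_t+iu(n_t-n_0)/k}\,d\varphi_1 .$$

These are the Fourier transforms of the Wigner function and of the classical density, for the *same* kick $V$.

**Theorem 1.** *In either regime, if $1\le t\le k^c$ and $|m|,|u|\le k^c$, then*

$$\mathbb E\,|G^{\rm q}_t(m,u)-G^{\rm c}_t(m,u)|\le k^{-c}. \tag{2.5}$$

*In regime (A), moreover, with $\Phi(u)=\int e^{-iuV'}$,*

$$\mathbb E\,|G^{\rm q}_t(0,u)-\Phi(u)^t|\le k^{-c}. \tag{2.6}$$

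The modulus is inside the expectation, so these statements concern individual rotators.

Put

$$d=\int V'^2,\qquad D=k^2d,\qquad \beta=d^{-3/2}\int|V'|^3 .$$

For $V_0=\cos\varphi$ and $\sigma\to0$, the rate $D$ is asymptotic to the familiar $k^2/2$.

**Theorem 2.** *In regime (A), let $\alpha=c/20$. With probability at least $1-k^{-\alpha/10}$ the following three statements hold.*

*(a) For all $1\le t\le k^\alpha$,*

$$\Big|\frac{\|(\hat n-n_0)\psi_t\|^2}{Dt}-1\Big|\le k^{-\alpha}.$$

*(b) For the same $t$, the distribution function of $(\hat n-n_0)/\sqrt{Dt}$ in the state $\psi_t$ is uniformly within $C\beta/\sqrt t$ of the standard normal one.*

*(c) Let $\phi_i$ be any orthonormal family of eigenfunctions of $U$ whose momentum amplitudes satisfy $|\phi_i(n)|\le e^{-|n-n_i|/l}$ for some centres $n_i$, with $l=k^{1+\alpha/10}$. Then*

$$\sum_i|\phi_i(n_0)|^2\le k^{-\alpha/10}.$$

So $t_R\ge k^\alpha$, and eigenfunctions of localization length at most $k^{1+\alpha/10}$ carry a vanishing part of the state.

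One may also fix $\sigma$, $n_0$ and a period as in Section 2.1, and vary only $k$. The expected fraction of exceptional $k$ in $[2^j,2^{j+1}]$ is at most $2^{-j\alpha/10}$, which is summable. Hence, for almost every fixed $V$, statements (a)–(c) hold for all $k$ outside a set of density zero.

## 3. Chaos in classical mechanics: a static kick as a source of noise

### 3.1 Cells of the circle

Let $\delta=\min(\epsilon,\nu)/(2s)$ in regime (A), and $\delta=\epsilon/(2s)$ in regime (B). Put

$$\tau=k^c,\qquad M=\lceil k^\delta\rceil,\qquad g=\tau^{-10},\qquad \Lambda=kM^{3/2-s}\tau^{-10s-2}.$$

Substituting the values of $c$ gives

$$\tau^{11}\le M\le k^{\epsilon/4},\quad k^{1-\epsilon}\le\Lambda\le k\tau^{-24},\quad T\Lambda\ge k^{-\epsilon},\quad MT\Lambda\ge\tau^{11}. \tag{3.1}$$

In regime (A) one also has $T\Lambda\ge k^{\nu/4}$.

Divide the circle into $M$ *cells* $I$ of length $w=2\pi/M$, with centres $z_I$. Let $\chi_I$ be supported in $I$, vanish within $gw$ of its ends, equal 1 beyond distance $2gw$ from them, and be linear in between. Put $\chi=\sum_I\chi_I$.

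The Lipschitz constant of $\chi$ is at most $k^\epsilon$. The supports of different $\chi_I$ are at least $k^{-\epsilon}$ apart. The set $\{\chi<1\}$ has measure $4g$.

**Lemma 1.** *On an enlarged probability space $V=Y+Z$, with $Y$ and $Z$ independent. On the support of $\chi_I$,*

$$-kZ(\varphi)=\vartheta_I+\mu_I(\varphi-z_I), \tag{3.2}$$

*where all $\vartheta_I,\mu_I$ are independent centred Gaussians, of standard deviations $\Lambda/M$ and $\Lambda$ respectively. Moreover, $\mathbb E\int|Z'|\le C\Lambda/(kg)$. Outside an event of probability $C/k$, both $\|Y'\|_{C^{2/3}}$ and $\|V'\|_{C^{2/3}}$ are at most $\log k$.*

*Proof.* Choose smooth $\omega_I$ supported in $I$, equal to 1 on the support of $\chi_I$, with $|\omega_I^{(j)}|\le C_j(M/g)^j$. For $v=(a_I,b_I)_I\in\mathbb R^{2M}$ put

$$Z_v=-\frac{\Lambda}{kM}\sum_I\big[a_I+b_IM(\varphi-z_I)\big]\omega_I .$$

The supports are disjoint. Differentiating, and interpolating between integer Sobolev norms, gives

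$$\|Z_v\|_{H^s}\le C\frac{\Lambda}{kM}\Big(\frac Mg\Big)^sM^{-1/2}|v|=C\tau^{-2}|v| .$$

Let $\iota v\in\ell^2$ be the coefficient sequence $\zeta$ for which the random part of (2.2) equals $Z_v$. Since $\sigma\ge\tau^{-1}$, we have $\|\iota\|\le1$.

Take an independent standard Gaussian vector $v'$ and set $v=\iota^*\zeta+(1-\iota^*\iota)^{1/2}v'$. Then $v$ is standard Gaussian and is uncorrelated with $\zeta-\iota v$. So $Z=Z_v$ is independent of $Y=V-Z$. Equation (3.2) and the bound on $Z'$ follow from the formula for $Z_v$.

Finally, $Y=\mathbb E[V\mid Y]$. Jensen's inequality and Fernique's theorem on exponential moments of Gaussian norms give

$$\mathbb E\exp\|Y'\|_{C^{2/3}}\le\mathbb E\exp\|V'\|_{C^{2/3}}\le C .$$

Markov's inequality finishes the proof. ∎

Until the end of Section 4, fix $Y$ with $\|Y'\|_{C^{2/3}}\le\log k$. Expectations are conditional on $Y$, and $t,|m|,|u|\le\tau$.

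### 3.2 The deterministic map and a Markov chain

Consider the chain

$$n_j=n_{j-1}-kY'(\varphi_j)+\mu_j,\qquad\varphi_{j+1}=\varphi_j+Tn_j, \tag{3.3}$$

with the same initial data as (2.1), and a *fresh* Gaussian $\mu_j$ of variance $\Lambda^2$ at each step. Let

$$\Gamma=\mathbb E\,e^{im\varphi_t+iu(n_t-n_0)/k}$$

for this chain.

Given the past, the next angle is a Gaussian of width $T\Lambda$ wrapped on the circle. It falls in a prescribed cell with probability at most $C/M+C/(MT\Lambda)\le C\tau^{-11}$. Since $\chi$ has period $w$ and $MT\Lambda\ge1$, it falls in $\{\chi<1\}$ with probability at most $Cg$. Thus, for one chain or two independent chains of $t$ steps,

$$\mathbb E\big[\#\{\text{visits to }\chi<1\}+\#\{\text{pairs of visits to the same cell}\}\big]\le C\tau^{-9}. \tag{3.4}$$

Now run one or two orbits of (2.1), with independent initial angles, and reveal $\mu_I$ when $I$ is first visited. By (3.2), they can be coupled to coincide with the chains until an event counted in (3.4) occurs. Hence $\mathbb EG^{\rm c}_t=\Gamma+O(\tau^{-9})$ and $\mathbb E|G^{\rm c}_t|^2=|\Gamma|^2+O(\tau^{-9})$. It follows that

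$$\mathbb E|G^{\rm c}_t-\Gamma|^2\le C\tau^{-9}. \tag{3.5}$$

In regime (A), $T\Lambda\ge k^{\nu/4}$. The angles of the chain are then independent and uniform, up to a total variation error smaller than any power of $k$. Dropping $\sum_j\mu_j$ from $n_t$ changes $\Gamma$ by at most $\tau^2\Lambda/k$. Replacing $\int e^{-iuY'}$ by $\Phi(u)$ changes its $t$-th power by at most $\tau^2\int|Z'|$. Therefore, for $m=0$,

$$\mathbb E|\Gamma-\Phi(u)^t|\le C\tau^{-9}. \tag{3.6}$$

## 4. Quantum pseudochaos: decoherence without an environment

### 4.1 The sum over symbolic trajectories

Let $N=\lfloor k^{1+\epsilon}\rfloor$, and let $\Pi$ project on $|n-n_0|\le N$. The contraction $\tilde R=\Pi R$ is convolution with

$$r(x)=\sum_{|n-n_0|\le N}e^{-iTn^2/2+inx}.$$

Under (2.3), Weyl's inequality for quadratic sums [18] gives $|r(x)|^2\le C(N^2/q+N\log q+q\log q)$. Thus

$$\sup|r|\le\rho:=k^{1/2+2\epsilon},\qquad\|\tilde R\|_{HS}^2\le\rho^2,\qquad 1\le\kappa:=\rho^2/\Lambda\le k^{5\epsilon}. \tag{4.1}$$

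To control both the mean and the variance of $G^{\rm q}_t$, I use $p=1$ or $2$ copies of the rotator. Put $\Psi=\psi_t^{\otimes p}$. For $p=2$ the symbol $O$ will mean $O\otimes O^*$, so that $\langle\Psi,O\Psi\rangle=|G^{\rm q}_t|^2$.

Insert $\chi$ at every kick and $\Pi$ at every free rotation, and call the resulting vector $\tilde\Psi$. For any operator $0\le B\le1$,

$$\|(1-B)v\|^2\le\|v\|^2-\|Bv\|^2 .$$

Telescoping over the fewer than $2t$ insertions and applying Cauchy–Schwarz gives a standard gentle measurement bound [19]:

$$\|\Psi-\tilde\Psi\|^2\le2t\,(1-\|\tilde\Psi\|^2). \tag{4.2}$$

A *symbolic trajectory* $\gamma$ assigns a cell to every element of $\mathcal V=\{1,\dots,p\}\times\{1,\dots,t\}$. Define

$$F_I=\chi_Ie^{-ikY}e^{i\mu_I(\varphi-z_I)} .$$

For $p=1$ and $\gamma=(I_1,\dots,I_t)$ put

$$\Psi_\gamma=F_{I_t}\tilde RF_{I_{t-1}}\cdots\tilde RF_{I_1}\psi_0 .$$

For $p=2$ take the tensor product. Then

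$$\tilde\Psi=\sum_\gamma\exp\Big(i\sum_{v\in\mathcal V}\vartheta_{\gamma(v)}\Big)\Psi_\gamma . \tag{4.3}$$

Since $\Lambda/M\ge k^{1/2}$, the phases $\vartheta_I$ modulo $2\pi$ are jointly uniform up to total variation error $CMe^{-k/2}$. In evaluating bounded functions of $\tilde\Psi$, I take them to be exactly uniform.

Call $\gamma$ *simple* if it is injective, and let $\Psi^\circ$ be the part of (4.3) with simple $\gamma$. Two trajectories are orthogonal under the phase average unless they visit each cell equally often. Hence $\Psi^\circ$ is orthogonal to $\tilde\Psi-\Psi^\circ$ in mean square.

Put $\Delta=1-\mathbb E\|\Psi^\circ\|^2$. Since $\|\tilde\Psi\|\le1$, both $\mathbb E\|\tilde\Psi-\Psi^\circ\|^2$ and $1-\mathbb E\|\tilde\Psi\|^2$ are at most $\Delta$. Together with (4.2), this gives

$$\big|\mathbb E\langle\Psi,O\Psi\rangle-\mathbb E\langle\Psi^\circ,O\Psi^\circ\rangle\big|\le C\sqrt{t\Delta}+k^{-1}. \tag{4.4}$$

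So unitarity controls all trajectories with repeated cells, once the simple ones are shown to carry nearly the whole norm. For the simple ones, the phase average gives

$$\mathbb E\langle\Psi^\circ,O\Psi^\circ\rangle=\sum_\pi S_\pi,\qquad S_\pi=\sum_{\gamma\ \rm simple}\mathbb E\langle\Psi_{\gamma\circ\pi},O\Psi_\gamma\rangle, \tag{4.5}$$

where $\pi$ runs over the permutations of $\mathcal V$.

### 4.2 Reordered trajectories do not interfere

**Lemma 2.** $\sum_{\pi\ne\rm id}|S_\pi|\le k^{-1/50}$.

*Proof.* There are four steps.

**Counting the permutations.** Join consecutive kicks in $\mathcal V$ to obtain a graph $P$ consisting of $p$ paths. The ket follows $P$, and the bra follows $P'=\pi P$. Call an edge of either graph *broken* if it does not belong to the other, ignoring orientation. Each graph has the same number $b$ of broken edges.

In each copy, $O$ multiplies by a phase and translates by $\pm u/k$. This shift is smaller than the distance between the supports of different $\chi_I$. So $S_\pi=0$ unless $\pi$ fixes the last vertex of each path. Under that condition $b=0$ forces $\pi={\rm id}$, and we may assume $b\ge1$.

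Removing the broken edges cuts $P$ into $b+p\le 2t$ *pieces*. The bra traverses each piece without interruption, in one of its two directions. The number of permutations with a given $b$ is therefore at most

$$(2t)^b\,(b+p)!\,2^{b+p}\le(4t)^{4b}. \tag{4.6}$$

Call the ends of the pieces *nodes*. If $h\le b+p$ pieces have more than one vertex, there are $b+p+h\le6b$ nodes.

**The factors of the integral.** Fix a simple $\gamma$, and write its term in $S_\pi$ as an integral over ket angles $x_v$ and bra angles $x'_v$. The cells are distinct, so the average over the $\mu_I$ factorizes. After integrating over the interior vertices of the pieces, three kinds of factor remain.

- A broken edge gives a kernel $r$ or $\bar r$, of modulus at most $\rho$.
- A node in cell $I$ gives $\mathbb E\,F_I(x)\overline{F_I(x')}$, of modulus at most $e^{-\Lambda^2(x-x')^2/2}$. The integral of this bound over $x'$ is at most $1/\Lambda$. At the $p$ last vertices $x'$ is determined by $x$, and the factor is at most 1. The initial state and $O$ contribute only phases at nodes.
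- A piece with two ends gives a *ladder* $L_J$, depending on the four angles at its ends and on its interior cells $J=(J_1,\dots,J_\ell)$, where $\ell\ge0$.

**The ladders.** I claim that

$$\sum_J\sup|L_J|\le\kappa^2\rho^2 , \tag{4.7}$$

where the sum is over sequences of distinct cells.

Let $A_J(y,x)$ be the kernel of $\tilde RF_{J_\ell}\tilde R\cdots F_{J_1}\tilde R$. The ladder is the expectation of $A_J$ times the conjugate of either $A_J$ or the kernel with $J$ reversed. By Cauchy–Schwarz it suffices to show

$$\sum_J\sup_{x,y}\mathbb E|A_J(y,x)|^2\le\kappa^2\rho^2 .$$

If $|f|\le\rho$ and $f_1\in L^2$, the Schur test for the Gaussian kernel gives

$$\mathbb E_{\mu_I}\Big|\int fF_If_1\Big|^2\le\Lambda^{-1}\|f\chi_If_1\|^2\le\kappa\|\chi_If_1\|^2. \tag{4.8}$$

For $\ell=0$ the claim is (4.1). For $\ell=1$, (4.8) gives the bound $\kappa\rho^2\|\chi_{J_1}\|^2$, whose sum is at most $\kappa\rho^2$.

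For $\ell\ge2$, put $B=\chi_{J_\ell}\tilde RF_{J_{\ell-1}}\cdots F_{J_2}\tilde R$. Applying (4.8) at the last cell bounds the average of $|A_J|^2$ by $\kappa\|BF_{J_1}r(\cdot-x)\|^2$. Expand this norm in an orthonormal basis and apply (4.8) at the first cell. The result is

$$\sup_{x,y}\mathbb E|A_J(y,x)|^2\le\kappa^2\,\mathbb E\|B\chi_{J_1}\|_{HS}^2 .$$

Since $\sum_IF_I^*F_I=\sum_I\chi_I^2\le1$ and $\|\tilde R\|\le1$, the squared Hilbert–Schmidt norms sum to at most $\|\tilde R\|_{HS}^2\le\rho^2$. This proves (4.7). Thus the bound on a piece does not depend on its length.

**Cancellation at the broken edges.** If all factors are bounded in modulus and then summed over cells, we obtain

$$M^{6b}\,\rho^{2b}\,\Lambda^{-(b+h)}(\kappa^2\rho^2)^h=M^{6b}\kappa^{b+3h}\le M^{6b}\kappa^{10b}. \tag{4.9}$$

We improve this by using $\|\tilde R\|\le1$.

View the broken edges and ladders as links between nodes. Every node has at most four links. No other link joins the two ends of a broken ket edge: a bra edge would make it unbroken, and a ladder would close a cycle in $P$.

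Select broken ket edges one at a time. After each choice, discard all broken ket edges touching its ends or their neighbours. This removes at most 16 edges. We obtain at least $b/16$ selected edges, pairwise disjoint and with no links between different ones.

Fix $\gamma$ and the angles at all nodes outside the selected edges. The remaining integral factorizes over those edges. After integrating the bra angles, each factor has the form

$$\iint f_1(y)\,r(y-x)\,f_2(x)\,dx\,dy ,$$

where $f_1,f_2$ contain the node factors and the other links at the two ends. Its modulus is at most $\|f_1\|_2\|f_2\|_2\le\sup|f_1|\sup|f_2|$. Each selected edge therefore costs 1 instead of $\rho$ in (4.9).

With (4.6), and $t,M\le k^\epsilon$, we conclude that

$$\sum_{\pi\ne\rm id}|S_\pi|\le\sum_{b\ge1}\big[(4t)^4M^6\kappa^{10}\rho^{-1/16}\big]^b\le\sum_{b\ge1}\big[256\,k^{60\epsilon-1/32}\big]^b\le k^{-1/50}.\qquad∎$$

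### 4.3 The diagonal terms are classical

For a simple trajectory, we may replace $\mu_{\gamma(v)}$ by independent variables $\mu_v$ attached to the kicks. With this convention define, for *every* $\gamma$,

$$W^{\rm q}_\gamma(O)=\mathbb E\langle\Psi_\gamma,O\Psi_\gamma\rangle .$$

For $p=1$, its counterpart in the chain (3.3) is

$$W^{\rm c}_\gamma(O)=\mathbb E\Big[e^{im\varphi_t+iu(n_t-n_0)/k}\prod_j\chi_{I_j}(\varphi_j)^2\Big].$$

For $p=2$ both weights are products over the two copies.

**Lemma 3.** *For $p=1$ and any sets of cells $\mathcal I_1,\dots,\mathcal I_t$,*

$$\Big|\sum_{\gamma\in\mathcal I_1\times\dots\times\mathcal I_t}\big(W^{\rm q}_\gamma(O)-W^{\rm c}_\gamma(O)\big)\Big|\le k^{-\epsilon/2}.$$

*Proof.* We remove the momentum cutoff and then compare the two evolutions of the observable.

**The cutoff.** Regard $(\Psi_\gamma)_\gamma$ as one vector, with squared norm $\sum_\gamma\mathbb E\|\Psi_\gamma\|^2$. Every step is a contraction.

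In the evolution without $\Pi$, use $[\hat n,F_I]=-iF_I'$. It shows that the norm of $\hat n-n_0$ applied to this vector grows by at most $k^\epsilon+k\log k+\Lambda$ per kick. By telescoping, removing all the projections changes the vector by at most

$$Ct^2k\log k/N\le C\tau^2k^{-\epsilon}\log k. \tag{4.10}$$

**One step.** Quantize $f(\varphi)e^{i\eta n}$ as

$${\rm Op}(fe^{i\eta n})=e^{i\eta\hat n/2}fe^{i\eta\hat n/2}.$$

This operator has norm $\sup|f|$. Conjugation by $R$ corresponds exactly to $a(\varphi,n)\mapsto a(\varphi+Tn,n)$, as one checks on $f=e^{ij\varphi}$.

A quantum kick acts on observables by $A\mapsto\sum_{I\in\mathcal I}\mathbb E\,F_I^*AF_I$. This map is a contraction in operator norm. It keeps $\eta$ and multiplies $f$ by

$$H^{\rm q}_\eta(\varphi)=\sum_{I\in\mathcal I}\mathbb E\,\overline{F_I(\varphi-\eta/2)}\,F_I(\varphi+\eta/2).$$

The classical kick multiplies $f$ by

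$$H^{\rm c}_\eta(\varphi)=e^{-\Lambda^2\eta^2/2}e^{-ik\eta Y'(\varphi)}\sum_{I\in\mathcal I}\chi_I(\varphi)^2 .$$

For $|\eta|\le\pi$, the regularity of $Y$ and $\chi_I$ gives

$$|H^{\rm q}_\eta-H^{\rm c}_\eta|\le Ce^{-\Lambda^2\eta^2/2}\big(k|\eta|^{5/3}\log k+k^\epsilon|\eta|\big)\le k^{-3/5}. \tag{4.11}$$

Only the frequencies $\eta_j=u/k+jT$ occur. If $|j|\le k^{1/4}$ and $|\eta_j|>\pi$, then (2.4) gives ${\rm dist}(\eta_j,2\pi\mathbb Z)\ge k^{-1/2}/2$. Both multipliers are then smaller than any power of $k$. Thus the final bound in (4.11) holds for all $|j|\le k^{1/4}$.

**High frequencies.** Evolve the classical observable backwards, as in the Fourier path method of Ref. [20]. Before each application of a kick it has the form $a=\sum_jf_j(\varphi)e^{i\eta_jn}$. Since $|a|\le1$, we have $|f_j|\le1$.

Write $b_j=f_jH^{\rm c}_{\eta_j}$. After the kick and the free rotation, the new coefficients are

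$$f^{\rm new}_j(\varphi)=\sum_{j'}\widehat{b_{j'}}(j-j')\,e^{i(j-j')\varphi}. \tag{4.12}$$

Put $w_j=e^{-\Lambda^2\eta_j^2/4}$. By (3.1), $w_j\le\exp(-j^2k^{-2\epsilon}/16)$ for $|j|\ge k^{2\epsilon}$. Hence $\sum_j(1+|j|)w_j\le Ck^{4\epsilon}$.

Since $|b_j|\le w_j$, formula (4.12) gives

$$\|f_j\|_{C^1}\le C(1+|j|)k^{4\epsilon}$$

at every step. The initial observable satisfies this bound too. Also $\|H^{\rm c}_{\eta_j}\|_{C^{2/3}}\le Cw_jk^\epsilon\log k$. Therefore

$$\sum_j\|b_j\|_{C^{2/3}}\le k^{10\epsilon},$$

and the terms with $|j|>k^{1/4}/2$ contribute at most $k^{-1}$.

Bernstein's estimate [21] states that $\sum_{|j|>Q}|\hat b(j)|\le C\|b\|_{C^{2/3}}Q^{-1/6}$. In (4.12), $|j|>k^{1/4}$ requires either $|j'|$ or $|j-j'|$ to exceed $k^{1/4}/2$. So at every step

$$\sum_{|j|>k^{1/4}}\sup|f_j|\le Ck^{-1}+Ck^{10\epsilon-1/24}\le k^{-1/25}.$$

**Adding the errors.** Applying the quantum kick to ${\rm Op}(a)$ now differs from quantizing the classically kicked $a$ by at most

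$$(2k^{1/4}+1)k^{-3/5}+2k^{-1/25}\le3k^{-1/25}$$

in operator norm. The quantum steps are contractions, so these errors add over the $t$ kicks. Finally, $\langle\psi_0,{\rm Op}(a)\psi_0\rangle=\int a(\varphi,n_0)\,d\varphi$. Adding (4.10) proves the lemma. ∎

### 4.4 The correspondence principle: proof of Theorem 1

Write $\Gamma_1=\Gamma$ and $\Gamma_2=|\Gamma|^2$. Lemma 3 with all cells allowed, together with (3.4), gives

$$\sum_\gamma W^{\rm q}_\gamma(O)=\Gamma_p+O(\tau^{-9}).$$

A nonsimple trajectory has $\gamma(v)=\gamma(v')=I$ for some pair $v\neq v'$ and some cell $I$. Apply Lemma 3, with the identity observable, to each of these at most $4t^2M$ possibilities. By (3.4) and (3.1),

$$\sum_{\gamma\ \rm nonsimple}W^{\rm q}_\gamma(1)\le C\tau^{-9}+Ct^2Mk^{-\epsilon/2}\le C\tau^{-9}.$$

Since $|W^{\rm q}_\gamma(O)|\le W^{\rm q}_\gamma(1)$, we obtain $S_{\rm id}=\Gamma_p+O(\tau^{-9})$. Lemma 2 and (4.5) then give

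$$\mathbb E\langle\Psi^\circ,O\Psi^\circ\rangle=\Gamma_p+O(\tau^{-9}).$$

Taking $m=u=0$ shows that $\Delta\le C\tau^{-9}$. Hence (4.4) yields

$$\mathbb EG^{\rm q}_t=\Gamma+O(\tau^{-4}),\qquad\mathbb E|G^{\rm q}_t|^2=|\Gamma|^2+O(\tau^{-4}).$$

Consequently $\mathbb E|G^{\rm q}_t-\Gamma|\le C\tau^{-2}$. Combine this with (3.5) and (3.6), and average over $Y$. The exceptional $Y$ contribute at most $C/k$. This proves (2.5) and (2.6). ∎

## 5. The relaxation time scale: diffusion and localization length

It remains to prove Theorem 2. Put $\lambda=k^\alpha$, so that $k^c=\lambda^{20}$, and abbreviate $G_t(u)=G^{\rm q}_t(0,u)$.

Some nonconstant real Fourier coefficient of $V_0$ is nonzero. The corresponding coefficient of $V$ has a density that is bounded near zero, uniformly in $\sigma$. Hence $\mathbb P(d<\lambda^{-1/4})\le C\lambda^{-1/8}$.

By Lemma 1, (2.6) and Markov's inequality, outside probability $C\lambda^{-1/8}$ we have

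$$d\ge\lambda^{-1/4},\qquad\|V'\|_{C^{2/3}}\le\log k,$$

and, simultaneously for all $t\le\lambda$,

$$|G_t(\lambda^{-4})-\Phi(\lambda^{-4})^t|\le\lambda^{-12},\qquad\int_{\lambda^{-4}\le|u|\le\lambda}|G_t(u)-\Phi(u)^t|\,\frac{du}{|u|}\le\lambda^{-2}. \tag{5.1}$$

We work on this event. Note that $1\le\beta\le\lambda^{1/8}\log k$.

**The energy.** The vector $e^{iuX}\psi_t$ is the state evolved with the translated kick $V(\varphi+u/k)$. Expanding its $t$ kick factors to first order gives $\|X\psi_t\|\le t\log k$ and, for $0<u\le1$,

$$\|(e^{iuX}-1-iuX)\psi_t\|\le C\big(tk^{-2/3}u^{5/3}\log k+t^2u^2\log^2k\big).$$

Moreover, $\|(e^{iuX}-1)\psi_t\|^2=2-2\,{\rm Re}\,G_t(u)$.

The function $\Phi(u)^t$ is the characteristic function of a sum of $t$ independent centred variables, each of variance $d$ and bounded by $\log k$. Therefore

$$\Big|u^{-1}\sqrt{2-2\,{\rm Re}\,\Phi(u)^t}-\sqrt{dt}\Big|\le ut^2\log^2k .$$

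Take $u=\lambda^{-4}$ and use (5.1). We obtain

$$\big|\,\|X\psi_t\|-\sqrt{dt}\,\big|\le C\lambda^{-2}\log^2k .$$

Since $\sqrt{dt}\ge\lambda^{-1/8}$, statement (a) follows.

**The Gaussian law.** Put $L=\sqrt t/(4\beta)$. Esseen's inequality [22] bounds the distance in (b) by

$$\frac1\pi\int_{-L}^L\big|G_t(v/\sqrt{dt})-e^{-v^2/2}\big|\,\frac{dv}{|v|}+\frac CL .$$

On this interval the classical estimate [22] is

$$|\Phi(v/\sqrt{dt})^t-e^{-v^2/2}|\le16\beta t^{-1/2}|v|^3e^{-v^2/3}.$$

The argument $u=v/\sqrt{dt}$ satisfies $|u|\le\lambda$. For $|u|\ge\lambda^{-4}$, the error of replacing $G_t$ by $\Phi^t$ is controlled by (5.1). For smaller $|u|$, use $|G_t(u)-\Phi(u)^t|\le2t|u|\log k$. The total is at most $C\beta/\sqrt t$, proving (b).

**The localization length.** Put $\ell=l\log^2k$. Each $\phi_i$ has mass at most $k^{-10}$ farther than $\ell$ from its centre. By Bessel's inequality, any interval of length $\ell$ contains at most $C\ell$ centres. Summing the exponential bounds shows that the centres with $|n_i-n_0|>\ell$ contribute at most $k^{-1}$ to the sum in (c).

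Let $P_0$ project on the remaining eigenfunctions. It commutes with $U$, and the Hilbert–Schmidt bound gives $\|1_{|n-n_0|>2\ell}P_0\|\le k^{-1}$. Hence

$$\|P_0\psi_0\|=\|P_0U^t\psi_0\|\le\|1_{|n-n_0|\le2\ell}\,\psi_t\|+k^{-1}.$$

At $t=\lfloor\lambda\rfloor$, statement (b) gives

$$\|1_{|n-n_0|\le2\ell}\,\psi_t\|^2\le\frac{C\ell}{\sqrt{Dt}}+\frac{C\beta}{\sqrt t}\le C\lambda^{1/10-3/8}\log^2k .$$

This proves (c) and completes Theorem 2. ∎

## 6. Conclusion: what is settled and what remains

For a typical kick, the interval between the logarithmic and power-law time scales does exist. Within it, an individual closed rotator follows the classical statistics. The decoherence required for this is supplied by the kick itself. Three limitations should be stated.

First, the exponent is far from the conjectured value 2, and I prove no upper bound on $t_R$. The constants have not been optimized, but the method requires $t^2\ll M$ so that cells are not revisited. Reaching $k^2$ needs another idea.

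Second, the perturbation in (2.2) may tend to zero as a power of $k$, but it cannot be omitted. The exact cosine kick remains outside the theorems.

Third, at fixed $K$ the allowed forces are Hölder rather than Lipschitz, and the comparison is with the classical map for the same perturbed kick. In the proof of (2.5), the restriction $s<5/2$ serves only to establish (3.4). For smoother kicks at fixed $K$, the correspondence on a power-law time scale is thus reduced to a purely classical question: how rarely does the chain (3.3) return to a cell or approach its ends?

## References

[1] B. Chirikov, *Linear and nonlinear dynamical chaos*, lectures, Ljubljana, 1994; arXiv, May 1997.

[2] G. Berman, G. Zaslavsky, Physica A **91** (1978) 450.

[3] G. Casati, B. Chirikov, J. Ford, F. Izrailev, Lecture Notes in Physics **93** (1979) 334.

[4] B. Chirikov, F. Izrailev, D. Shepelyansky, Sov. Sci. Rev. C **2** (1981) 209.

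[5] S. Fishman, D. Grempel, R. Prange, Phys. Rev. Lett. **49** (1982) 509.

[6] A. Altland, M. Zirnbauer, Phys. Rev. Lett. **77** (1996) 4536; C. Tian, A. Altland, arXiv:1001.4322.

[7] G. Benenti, G. Casati, J. Gong, Z. Zou, arXiv:2604.12316.

[8] J. Bourgain, Ann. of Math. **156** (2002) 249.

[9] Y. Shi, L. Wen, *All coupling Anderson localization in the quantum kicked rotor model*, arXiv:2611.18320.

[10] A. Bouzouina, D. Robert, Duke Math. J. **111** (2002) 223.

[11] M. Ingremeau, M. Vogel, arXiv:2306.11617; J. Moy, arXiv:2610.09869.

[12] F. Hernández, D. Ranard, C. J. Riedel, arXiv:2306.13717.

[13] L. Erdős, M. Salmhofer, H.-T. Yau, Acta Math. **200** (2008) 211.

[14] H.-T. Yau, J. Yin, arXiv:2501.01718.

[15] A. Blumenthal, J. De Simoi, K. Zhang, arXiv:1806.06398.

[16] M. Berry, Proc. R. Soc. A **400** (1985) 229.

[17] M. Zhandry, *How to record quantum queries*, CRYPTO 2019; F. Ma, H.-Y. Huang, arXiv:2410.10116.

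[18] H. Montgomery, *Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis*, Ch. 3.

[19] A. Winter, IEEE Trans. Inf. Theory **45** (1999) 2481; J. Gao, Phys. Rev. A **92** (2015) 052331.

[20] A. Rechester, R. White, Phys. Rev. Lett. **44** (1980) 1586; A. Rechester, M. Rosenbluth, R. White, Phys. Rev. A **23** (1981) 2664.

[21] Y. Katznelson, *An Introduction to Harmonic Analysis*, Section I.6.

[22] V. Petrov, *Sums of Independent Random Variables*, Ch. V.
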